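# Commuting Frobenius lifts: toric uniformization and the Λ-form of Hilbert's twelfth problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integral separated scheme of finite type over $\mathbb Z$ with commuting Frobenius lifts is, after normalization, a finite quotient of a toric scheme. This establishes the toric uniformization predicted by Borger. We also answer a question of Borger and de Smit. Such schemes can generate the ray class fields of a number field $K$ only when $K$ is $\mathbb Q$ or imaginary quadratic.

## 1. Introduction

Let $K$ be a number field. A **Λ-scheme over $K$** is a separated flat $O_K$-scheme $X$ of finite type with commuting $O_K$-endomorphisms $\psi_{\mathfrak q}$, indexed by a cofinite set $\mathcal P$ of primes. We require that $\psi_{\mathfrak q}$ induce the $\mathrm N\mathfrak q$-power Frobenius on the fibre $X_{\mathfrak q}$. Define $\psi_{\mathfrak a}$ multiplicatively for ideals supported on $\mathcal P$. A point of $X(\overline K)$ is **special** if its orbit under the $\psi_{\mathfrak a}$ is finite.

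When $K=\mathbb Q$, $X$ is affine and $\mathcal P$ contains all primes, this structure is a λ-ring structure [W].

We settle two problems.

1. Borger [B] proposed Λ-schemes as schemes over the field with one element. He expected that "all examples of finite type come from toric varieties, in a certain precise sense", and called this the toric uniformization theorem.
2. Borger and de Smit [BS2, (Q1)] asked whether the periodic loci of one Λ-scheme over $K$ can generate the ray class fields of $K$. The points of these loci are special.

### Previous results

Clauwens [C] classified the λ-structures on $\mathbb Z[x]$. Borger and de Smit treated relative dimension zero [BS1]. They also answered (Q1) positively for $\mathbb Q$ and for imaginary quadratic fields [BS2]. In arbitrary dimension, Borger [B] proved that smooth proper Λ-schemes over $\mathbb Q$ have abelian Artin–Tate cohomology, and that Λ-schemes of finite type over $\mathbb Z$ have cyclotomic points.

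The strongest related results I know come from dynamics.

- Ji, Song and Xie [JSX], extending Dinh and Sibony [DS], treat commuting *polarized* endomorphisms of normal projective varieties with multiplicatively independent degrees. After iteration, these are quotients of isogenies of torus torsors over abelian varieties.
- Ji, Xie and Zhang [JXZ] uniformize by a torus any dominant affine endomorphism with a dense, almost invariant set of cyclotomic integral points *of bounded house*.

Both conclusions hold over an algebraically closed field. A general Λ-scheme comes with neither a polarization nor an archimedean bound, and its Frobenius lifts are not assumed finite.

### New results

Let $T=\mathbb G_m^d$, with coordinates $t=(t_1,\dots,t_d)$. Write $[n]$ for $t_i\mapsto t_i^n$. For $n$ prime to $m$, let $\Psi_n$ act on $\mathbb Q(\mu_m)(t)$ by $\zeta\mapsto\zeta^n$ and $t_i\mapsto t_i^n$. We use the same letter for a morphism and its action on functions.

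An automorphism of $\mathbb Q(\mu_m)(t)$ is **monomial** if it preserves the group $\mu_m\,t^{\mathbb Z^d}$. A **toric scheme** over a ring $A$ is a normal separated $A$-scheme of finite type that contains $T_A$ as a fibrewise dense open subscheme, and to which the translation action extends.

**Theorem A.** *Let $X$ be an integral Λ-scheme over $\mathbb Q$ with image $\operatorname{Spec}\mathbb Z[1/N]$ in $\operatorname{Spec}\mathbb Z$, and with $\mathcal P=\{p\nmid N\}$. There exist an integer $m$ with the same prime factors as $N$, a toric scheme $Y$ over $\mathbb Z[1/N,\mu_m]$, and a finite surjective morphism $Y\to X$ such that:*

1. *for every $n$ prime to $N$, the map $\Psi_n$ extends to $Y$ and lies over $\psi_n$;*
2. *the normalization of $X$ is $Y/G$ for a finite group $G$ of monomial automorphisms.*

**Corollary.** *Let $R$ be a λ-ring that is a finitely generated domain in which no prime number is invertible. Then $R$ is a λ-subring of $\mathbb Z[t_1^{\pm1},\dots,t_d^{\pm1}]$, where $\psi_n t_i=t_i^n$. The normal rings $R$ of this kind are exactly the rings $\mathbb Z[M]^G$, where $M$ is a finitely generated saturated submonoid of a lattice and $G\subset\operatorname{Aut}M$ is finite.*

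Let $\mathbf V\subset\operatorname{Res}_{K/\mathbb Q}\mathbb G_m$ be the identity component of the Zariski closure of $O_K^\times$. For an ideal $\mathfrak m$, let $O_{\mathfrak m}^+$ be the monoid of totally positive $\alpha\in O_K$ with $\alpha\equiv1\bmod\mathfrak m$.

**Theorem B.** *Let $X$ be a Λ-scheme over $K$, and let $K_X$ be the field generated by its special points.*

1. *For some $\mathfrak m$, we have $\psi_{(\alpha)}=\psi_{(\beta)}$ on $X_{\rm red}$ whenever $\alpha,\beta\in O^+_{\mathfrak m}$ and $\alpha/\beta\in\mathbf V(\mathbb Q)$.*
2. *The field $K_X$ is abelian over $K$. It is fixed, under the reciprocity map, by an open subgroup of $\mathbf V(\mathbb A_f)$. If $K$ is totally real, $K_X$ lies in a finite extension of $K\mathbb Q^{\rm ab}$.*
3. *If $K$ is neither $\mathbb Q$ nor imaginary quadratic, some ray class field with modulus supported on $\mathcal P$ is not contained in $K_X$.*

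Thus, for cofinite $\mathcal P$, question (Q1) has a negative answer for every field not covered by [BS2]. So do its refinements (Q2) and (Q3).

### Method

A motivation for studying commuting lifts is the work of Buium and Miller [BM]. They regard Frobenius lifts as partial derivatives and their commutators as curvature, so a Λ-structure is an analogue of a flat connection. They compute curvature from the action on the cotangent space at a fixed point, relate commuting lifts to class field theory, and deduce equivariance of canonical constructions from uniqueness.

Our argument has analogous steps, with different primes as the directions. Class field theory determines the linear part of the $\psi_{\mathfrak a}$ at a suitable point (§3). Uniqueness then makes the canonical coordinates at different primes coincide, and their simultaneous integrality forces algebraicity (§5). No theorem of [BM] is needed.

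"Almost all" means all but finitely many. Throughout, $d=\dim X_K$.

## 2. Teichmüller points

Fix $\mathfrak q\in\mathcal P$ with uniformizer $\varpi$, and a rank one valuation ring $\mathcal V$ dominating $O_{K,\mathfrak q}$. If $y,y'\in X(\mathcal V)$ have the same reduction $a$, put
$$\operatorname{dist}(y,y')=\max_{g\in\mathcal O_{X,a}}|g(y)-g(y')|<1.$$
Since $\psi_{\mathfrak q}g\equiv g^{\mathrm N\mathfrak q}\bmod\varpi$,
$$\operatorname{dist}(\psi_{\mathfrak q}y,\psi_{\mathfrak q}y')\le\max\big(|\varpi|,\operatorname{dist}(y,y')\big)\operatorname{dist}(y,y').\tag{1}$$

Let $\mathbb C_{\mathfrak q}$ be a completed algebraic closure of $K_{\mathfrak q}$. A point of $X(\mathbb C_{\mathfrak q})$ is **integral** if it extends to the valuation ring. It is **Teichmüller** if it is integral and $\psi_{\mathfrak q}$-periodic. The following facts are essentially standard; compare [B, BS2].

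**Lemma 1.**

(a) *Each $a\in X(\overline{\mathbb F}_{\mathfrak q})$ has a unique Teichmüller lift $[a]$. Lifting is compatible with morphisms that commute with $\psi_{\mathfrak q}$. Inertia fixes $[a]$, and $\psi_{\mathfrak q}$ acts on it as the Galois Frobenius.*

(b) *Integral $\psi_{\mathfrak q}$-preperiodic points are algebraic and special.*

(c) *If $X$ is integral and $X_{\mathfrak q}\neq\emptyset$, the Teichmüller points are Zariski dense and $\psi_{\mathfrak q}$ is dominant.*

(d) *A special point $y$ is defined over an abelian extension of $K$. For $\mathfrak a$ prime to a finite set depending on $y$, the point $\psi_{\mathfrak a}y$ is the image of $y$ under the Artin symbol of $\mathfrak a$.*

(e) *Each irreducible component of $X$ is stable under almost all $\psi_{\mathfrak q}$.*

*Proof.* (a) By flatness, $a$ has an integral lift. If $\psi_{\mathfrak q}^r$ fixes $a$, then by (1) the iterates of this lift under $\psi_{\mathfrak q}^r$ converge to a fixed point. Uniqueness also follows from (1), and it implies the other claims.

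(b) The subscheme $\{\psi_{\mathfrak q}^i=\psi_{\mathfrak q}^{i+r}\}$ has finite fibre over $\mathfrak q$, so it is quasi-finite near that fibre. Its integral points are therefore algebraic and finite in number. Every $\psi_{\mathfrak a}$ preserves this set.

(c) The closure of the Teichmüller points is flat and contains the $d$-dimensional fibre $X_{\mathfrak q}$, so it is $X$. The map $\psi_{\mathfrak q}$ permutes these points.

(d) Let $Z$ be the finite set of Galois conjugates of the orbit of $y$. At almost all places, the points of $Z$ are integral with distinct reductions. At such a place $\psi_{\mathfrak q}$ and the Galois Frobenius agree on $Z$. Hence Frobenius elements are central in $\operatorname{Gal}(K(Z)/K)$, and Chebotarev's theorem applies.

(e) For almost all $\mathfrak q$, the component has a point over $\mathfrak q$ lying on no other component. The map $\psi_{\mathfrak q}$ fixes this scheme point, so it sends generizations of it to generizations of it. ∎

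When $X$ is not proper, preimages of integral points need not be integral. The next lemma controls this uniformly.

**Lemma 2.** *Let $X$ be integral, let $f=\psi_{\mathfrak p}$ be dominant, and let $U\subset X$ be a dense open set over which $f$ is finite. For almost all $\mathfrak q$ the following holds. If $y\in X(\mathbb C_{\mathfrak q})$ is $\psi_{\mathfrak q}$-periodic, and $f(y)$ is an integral point of $X$ lying in $U(\mathbb C_{\mathfrak q})$, then $y$ is integral.*

*Proof.* Factor $f$ as $X\xrightarrow{j}X'\xrightarrow{\nu}X$, where $X'$ is the relative normalization. Then $X'$ is integral, $\nu$ is finite, and $j$ is an isomorphism over $\nu^{-1}U$.

By functoriality the $\psi_{\mathfrak q}$ act on $X'$, compatibly with $j$ and $\nu$. For almost all $\mathfrak q$, the fibre $X'_{\mathfrak q}$ is reduced and $\nu^{-1}U$ is dense in it. For these $\mathfrak q$, the map $\psi_{\mathfrak q}$ lifts Frobenius on $X'$.

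The set $j(X)$ is constructible and stable under the $\psi_{\mathfrak q}$. Let $B$ be the closure of $X'_K\setminus j(X)$ in $X'$. It is flat and disjoint from $\nu^{-1}U$. For almost all $\mathfrak q$ we have $X'_{\mathfrak q}\subset j(X)\cup B$.

*We claim that $B$ is stable under almost all $\psi_{\mathfrak q}$.* Let $\xi$ be a generic point of $B$, so $\xi\notin j(X)$. For almost all $\mathfrak q$, we can choose a generic point $\eta$ of $\overline{\{\xi\}}_{\mathfrak q}$ lying on no other component of $B$.

The ring $\widehat{\mathcal O}_{X',\eta}$ is $\varpi$-torsion-free. Modulo $\varpi$ it is reduced, by excellence, and its Frobenius is finite. So $\psi_{\mathfrak q}$ is injective and finite on this ring, hence surjective on its spectrum. By faithful flatness, $\xi=\psi_{\mathfrak q}(\xi')$ for some generization $\xi'$ of $\eta$.

Then $\xi'\in X'_K\setminus j(X)\subset B$. Since $\mathcal O_{B,\eta}$ is a one-dimensional domain, $\xi'=\xi$. This proves the claim.

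Now $j(y)$ is periodic, and it is integral because $\nu$ is finite. So it is Teichmüller. It lies outside $B$, and Lemma 1(a), applied to $B$, shows that its reduction also lies outside $B$. That reduction is therefore $j(a)$ for some $a\in X(\overline{\mathbb F}_{\mathfrak q})$. Hence $j([a])=j(y)$. This point lies in $\nu^{-1}U$, so $y=[a]$. ∎

## 3. The linear part at a fixed point

The next lemma is a form of the Dwork and Lubin–Tate lemmas. It yields the canonical coordinates of Katz [K].

**Lemma 3.** *Let $W$ be the Witt ring of a perfect field of characteristic $p$. Put $R=W[[z_1,\dots,z_d]]$ and $J=(z_1,\dots,z_d)$. Let $\varphi$ be a Frobenius-semilinear endomorphism of $R$ with $\varphi J\subset J$ and $\varphi g\equiv g^p\bmod p$.*

*Suppose $e\in J/J^2$ satisfies $\varphi e=pe$. Then there is a unique $t_e\in W[1/p][[z]]$ with $t_e=1+e+\cdots$ and $\varphi t_e=t_e^p$. It lies in $R$.*

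*Proof.* Let $n\ge2$. Suppose the sum $t'$ of the terms of degree less than $n$ has been determined and lies in $R$. The term $\tau$ of degree $n$ must satisfy
$$(p-\varphi_n)\tau=(\varphi t'-t'^p)_n,$$
where $\varphi_n$ is the action on $J^n/J^{n+1}$. The right side is divisible by $p$. Since $\varphi_1$ is divisible by $p$, the map $\varphi_n$ is divisible by $p^n$. So $1-\varphi_n/p$ is bijective on $J^n/J^{n+1}$, and there is a unique solution, which is integral. ∎

**Proposition 4.** *Let $X$ be an integral Λ-scheme over $K$. There exist a smooth special point $x$, a prime $p$, an ideal $\mathfrak m$, and a continuous representation $\rho$ of $\{u\in(O_K\otimes\mathbb Z_p)^\times:u\equiv1\bmod\mathfrak m\}$ in $\mathrm{GL}_d(\mathbb Z_p)$ with the following properties, for all $\alpha,\beta\in O_{\mathfrak m}^+$.*

(a) *The map $\psi_{(\alpha)}$ fixes $x$. Its differential is $\rho(\alpha)$ in a fixed basis of $T_xX\otimes\mathbb C_p$.*

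(b) *If $\rho(\alpha)=\rho(\beta)$, then $\psi_{(\alpha)}=\psi_{(\beta)}$.*

(c) *If $K=\mathbb Q$, then $\rho(\alpha)=\alpha\cdot\mathrm{Id}$.*

*Proof.* **Step 1: the point.** Choose $\mathfrak p\in\mathcal P$ with $K_{\mathfrak p}=\mathbb Q_p$ such that $X$ has a smooth point over $\mathfrak p$. In étale coordinates there, write $\psi_{\mathfrak p}z_i=z_i^p+pg_i$. The determinant of $p^{-1}d\psi_{\mathfrak p}$ modulo $p$ is given by
$$\bigwedge_i(z_i^{p-1}dz_i+dg_i)=(z_1\cdots z_d)^{p-1}dz_1\wedge\dots\wedge dz_d+\text{(exact form)}.$$
This is nonzero by the Cartier isomorphism, as observed in [MS].

Take $U$ as in Lemma 2. Choose $\bar x\in X(\overline{\mathbb F}_p)$ where this form is nonzero, and outside the closure of $X_K\setminus U$. This is possible because that closure has fibres of dimension less than $d$. Put $x=[\bar x]$.

**Step 2: coordinates.** Let $W=W(\overline{\mathbb F}_p)$. Let $R$ be the completed local ring of $X_W$ at $\bar x$, and $J$ the ideal of $x$. Combining $\psi_{\mathfrak p}$ with the Frobenius of $W$ gives an endomorphism $\varphi$ as in Lemma 3.

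The map $\varphi/p$ is bijective on $J/J^2$. By Lang's theorem, its fixed vectors form a free $\mathbb Z_p$-module with a basis $e_1,\dots,e_d$ that is also a $W$-basis of $J/J^2$. Put $t_i=t_{e_i}$. Then $R=W[[t_1-1,\dots,t_d-1]]$.

If $\psi_{\mathfrak a}$ fixes $x$, it acts on $R$ and commutes with $\varphi$. Uniqueness in Lemma 3 gives
$$\psi_{\mathfrak a}t_i=\prod_j t_j^{\,r_{ij}(\mathfrak a)},\tag{2}$$
where $r(\mathfrak a)\in M_d(\mathbb Z_p)$ is the matrix of its differential. Since $X$ is integral and separated, $r(\mathfrak a)$ determines $\psi_{\mathfrak a}$.

Let $\Theta\cong\mu_{p^\infty}^d$ be the set of points reducing to $\bar x$ at which all the $t_i$ are $p$-power roots of unity. If $\psi_{\mathfrak p}^k$ fixes $x$, then $r(\mathfrak p^k)\equiv0\bmod p$. So each point of $\Theta$ is sent to $x$ by an iterate of $\psi_{\mathfrak p}$. By Lemma 1(b), these points are special.

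**Step 3: reciprocity on all of $\Theta$.** Choose a finite set $S$ of primes, containing those above $p$, such that for $\mathfrak q\notin S$:

- Lemma 2 holds;
- $x$ is integral at every place above $\mathfrak q$;
- some iterate of $\psi_{\mathfrak q}$ fixes the finite set $\Theta[p]$ pointwise.

The last condition can be met by Lemma 1(d). By (2), that iterate permutes each $\Theta[p^k]$. So every $y\in\Theta$ is $\psi_{\mathfrak q}$-periodic.

The points $\psi_{\mathfrak p}^iy$ are then also $\psi_{\mathfrak q}$-periodic. They lie in $U$ by the choice of $\bar x$, and one of them is $x$. By Lemma 2 and descending induction on $i$, the point $y$ is Teichmüller at every place above $\mathfrak q$.

Thus the abelian extension $L=K(\Theta)$ is unramified outside $S$, and
$$\psi_{\mathfrak a}y=(\mathfrak a,L/K)\,y\qquad\text{for all }y\in\Theta\text{ and all }\mathfrak a\text{ prime to }S.\tag{3}$$

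**Step 4: the representation.** By (2), (3) and Chebotarev's theorem, $\operatorname{Gal}(L/K(x))$ acts on $\Theta$ by group automorphisms. It therefore embeds continuously in $\mathrm{GL}_d(\mathbb Z_p)$, with $(\mathfrak a,L/K)\mapsto r(\mathfrak a)$.

In particular $\operatorname{Gal}(L/K)$ has an open pro-$p$ subgroup. So for $v\in S$ not above $p$, the reciprocity map has finite image on $O_v^\times$. For a sufficiently divisible $\mathfrak m$ with support $S$, global reciprocity gives
$$((\alpha),L/K)=\prod_{v\mid p}\operatorname{rec}_v(\alpha)^{-1}\in\operatorname{Gal}(L/K(x))\qquad(\alpha\in O^+_{\mathfrak m}).$$
The right side defines $\rho$, and (a) and (b) follow.

If $K=\mathbb Q$, the Artin symbol of $\alpha$ on $L(\mu_{p^\infty})$ lies in the inertia group at $p$. It raises $p$-power roots of unity to the power $\alpha$. Inertia fixes $W$, so this element acts on $\Theta$ as the scalar $\alpha$. This proves (c). ∎

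## 4. Proof of Theorem B

Let $\mathcal L_p$ be the $\mathbb Q$-span of the $p$-adic logarithms of algebraic numbers that are $p$-adic units. We use the $p$-adic **Waldschmidt–Masser theorem** [Wa, D]:

> Suppose an $a\times b$ matrix over $\mathcal L_p$ has rank less than $ab/(a+b)$. Then, after invertible rational row and column operations, it has a zero block of size $a'\times b'$ with $a'/a+b'/b>1$.

The next lemma follows the approach of Waldschmidt and Henniart [H] to locally algebraic characters. Let $\sigma$ run over the $g=[K:\mathbb Q]$ embeddings of $K$ in $\mathbb C_p$. Assume $p\mid\mathfrak m$, and let $\Gamma$ be the group generated by $O^+_{\mathfrak m}$.

**Lemma 5.** *Let $\lambda(\gamma)=\sum_\sigma c_\sigma\log\sigma\gamma$, with $c_\sigma\in\mathbb C_p$.*

(a) *If $\lambda(\Gamma)$ lies in a number field, all $c_\sigma$ vanish.*

(b) *If $\lambda(\Gamma)\subset\mathcal L_p$, all $c_\sigma$ are rational.*

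*Proof.* By Chebotarev's theorem, choose $\alpha_1,\alpha_2,\ldots\in O^+_{\mathfrak m}$ generating primes above distinct totally split rational primes. They generate a free abelian group $\Gamma_0$. For $1\ne\gamma\in\Gamma_0$, prime factorization shows that the $\sigma\gamma$ are multiplicatively independent. Hence their logarithms are $\mathbb Q$-linearly independent.

Suppose $\lambda$ vanishes on independent elements $\gamma_1,\dots,\gamma_b\in\Gamma_0$ with $b>g^2$. If some $c_\sigma\neq0$, the matrix $(\log\sigma\gamma_j)$ has rank at most $g-1<gb/(g+b)$. The resulting zero block contradicts the independence just noted. Therefore:

$(*)$ If $\lambda$ vanishes on a subgroup of $\Gamma_0$ of rank greater than $g^2$, all $c_\sigma$ vanish.

Since $\Gamma_0$ has infinite rank, this gives (a).

For (b), take $b=2(g+1)^2$ and append the row $(\lambda(\alpha_j))_{j\le b}$ to $(\log\sigma\alpha_j)_{j\le b}$. The rank is at most $g<(g+1)b/(g+1+b)$, so the theorem gives a zero block. By independence, $a'=1$ and the corresponding row combination involves $\lambda$. Then $b'>b/2$. So $\lambda-\sum r_\sigma\log\sigma$ vanishes on a subgroup of rank greater than $g^2$, for some $r_\sigma\in\mathbb Q$. Apply $(*)$. ∎

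*Proof of Theorem B.* **(1)** By Lemma 1(e), we may assume that $X$ is integral. Take $\rho$ from Proposition 4. After making $\mathfrak m$ more divisible,
$$\rho(\alpha)=\exp\Big(\sum_\sigma C_\sigma\log\sigma\alpha\Big)$$
for commuting endomorphisms $C_\sigma$ of $T_xX\otimes\mathbb C_p$.

In a basis defined over $K(x)$, the matrix $\rho(\alpha)$ has entries in $K(x)$. So does the logarithm of its unipotent part, which equals $\sum C_\sigma^{\rm nil}\log\sigma\alpha$. By Lemma 5(a), the $C_\sigma$ are semisimple. The eigenvalues of $\rho(\alpha)$ are algebraic, so by Lemma 5(b) each joint eigenvalue $(c_\sigma)$ of the $C_\sigma$ is rational.

Choose $k\ge1$ with all $kc_\sigma\in\mathbb Z$, and consider the algebraic character $\chi=\prod\sigma^{kc_\sigma}$. For a unit $\varepsilon\in O^+_{\mathfrak m}$ we have $\psi_{(\varepsilon)}=\mathrm{id}$, so $\log\chi(\varepsilon)=0$. Thus $\chi(O_K^\times)$ is finite, and $\chi$ is trivial on $\mathbf V$. It follows that $\rho(\alpha)=\rho(\beta)$ when $\alpha/\beta\in\mathbf V(\mathbb Q)$. Apply Proposition 4(b).

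**(2)** The field $K_X$ is abelian by Lemma 1(d). By weak approximation for tori, the closure of $\mathbf V(\mathbb Q)$ in $\prod_v\mathbf V(\mathbb Q_v)$ has finite index [PR, §7.3]. Choose an open subgroup $H\subset\mathbf V(\mathbb A_f)$ of unit ideles congruent to $1$ modulo $\mathfrak m$, with $\{1\}_\infty\times H$ contained in this closure.

Let $h\in H$ and let $y$ be special. Take $\mathfrak m'$ divisible by $\mathfrak m$, by the finite conductor of $K(y)$, and by the exceptional primes in Lemma 1(d). Choose a totally positive $\gamma\in\mathbf V(\mathbb Q)$ congruent to $h$ modulo $\mathfrak m'$. Write $\gamma=\alpha/\beta$ with $\alpha\in O^+_{\mathfrak m}$ and $\beta\in O^+_{\mathfrak m'}$.

By (1) and Lemma 1(d), the Artin symbol of $(\gamma)$ fixes $y$. On $K(y)$ this symbol is $\operatorname{rec}(h)^{-1}$. So $\operatorname{rec}(H)$ fixes $K_X$.

If $K$ is totally real, $\mathbf V$ is the norm-one torus, by Dirichlet's unit theorem. The cyclotomic character of a unit idele is the inverse of its norm. Hence $\operatorname{rec}(H)$ has finite index in $\operatorname{Gal}(K^{\rm ab}/K\mathbb Q^{\rm ab})$.

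**(3)** Here $O_K^\times$ is infinite, so $\dim\mathbf V>0$. The group $H$ contains $\prod\mathbf V(\mathbb Z_\ell)$ over all large totally split $\ell$. This product contains an infinite group $H_2$ of exponent two.

Consider the union of the ray class fields with modulus supported on $\mathcal P$. Its Galois group over the Hilbert class field is
$$\Big(\prod_{\mathfrak q\in\mathcal P}O_{\mathfrak q}^\times\Big)\Big/\,\overline{O_K^\times}.$$
The group $\overline{O_K^\times}$ is a topologically finitely generated abelian profinite group, so its $2$-torsion is finite. Thus $H_2$ acts nontrivially on this union, while it fixes $K_X$. ∎

## 5. Birational uniformization over $\mathbb Q$

The next lemma is a case of the algebraicity criteria of the Chudnovskys, André and Bost; see [Bo]. We include a proof.

**Lemma 6.** *Let $E\subset\mathbb C$ be a number field and $b\geq1$ an integer. Let $f\in O_E[1/b][[s_1,\dots,s_d]]$ converge near $0$ at every place of $E$. If $f(e^{u_1}-1,\dots,e^{u_d}-1)$ extends meromorphically to $\mathbb C^d$, then $f$ is algebraic over $E(s)$.*

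*Proof.* We may assume $d\ge1$. Choose an integer $c\ge1$ with $f_1(s)=cf(cs)\in O_E[[s]]$. Suppose $f_1$ is transcendental. For large $D$, put
$$L=\big\lfloor(D^{d+1}/(2[E:\mathbb Q]))^{1/d}\big\rfloor,$$
so that $L/D\to\infty$. Below, $C$ denotes constants independent of $D$ and of the radius $r$.

For $j<D$, the coefficients of degree at most $k$ in $f_1^j$ have all conjugates bounded by $C^{k+D}$. Siegel's lemma gives a nonzero $P\in\mathbb Z[s,Z]$, of degree less than $D$ in each variable and with coefficients at most $C^L$, such that $P(s,f_1)$ has order $k\ge L$. Let $\beta\neq0$ be one of its coefficients of degree $k$. All conjugates of $\beta$ are at most $C^k$.

Substitute $s_i=(e^{u_i}-1)/c$. By Cartan's Theorem A, there is an entire function $h(u)$ with $h(0)=1$ such that $hf_1$ is entire. Then $h^DP(s,f_1)$ is entire and has $\beta c^{-k}$ as a Taylor coefficient of degree $k$. Cauchy's inequality on the polydisc of radius $r$ gives $|\beta|\le(C/r)^kC_r^D$, with $C_r$ independent of $D$. Hence
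$$1\le|\mathrm N_{E/\mathbb Q}\beta|\le(C/r)^kC_r^D.$$
Taking $r=2C$ and letting $D\to\infty$ gives a contradiction. ∎

From now on $X$ is an integral Λ-scheme over $\mathbb Q$, with function field $F$.

**Proposition 7.** *For some $m$, with $E=\mathbb Q(\mu_m)$, there is an embedding $F\subset E(t_1,\dots,t_d)$ under which $\Psi_n$ restricts to $\psi_n$ for all $n$ prime to $m$. The associated rational map $\pi:T_E\to X$ is a morphism.*

*Proof.* **Formal coordinates.** Let $\sigma_n\in\operatorname{Gal}(E/\mathbb Q)$ be $\zeta\mapsto\zeta^n$. By Proposition 4, Lemma 1(d) and the Kronecker–Weber theorem, there are $m$ and a smooth point $x\in X(E)$ such that
$$\psi_nx=\sigma_nx\ \text{ if }(n,m)=1,\qquad d_x\psi_n=n\cdot\mathrm{Id}\ \text{ if }n\equiv1\bmod m.$$

So $\widetilde\psi_n=\psi_n\otimes\sigma_n$ acts on $\widehat{\mathcal O}_{X_E,x}$. Let $J$ be the maximal ideal. On $J/J^2$, the operators $\widetilde\psi_n/n$ define a semilinear action of $\operatorname{Gal}(E/\mathbb Q)$. By Hilbert's Theorem 90, there is a basis $e_i$ with $\widetilde\psi_ne_i=ne_i$ for all $n$ prime to $m$.

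Put $n_0=m+1$. The operator $\widetilde\psi_{n_0}$ acts on $J^j/J^{j+1}$ as $n_0^j$. So $e_i$ has a unique lift $u_i\in J$ with $\widetilde\psi_{n_0}u_i=n_0u_i$. Commutation and uniqueness give $\widetilde\psi_nu_i=nu_i$ for all $n$ prime to $m$. Put $t_i=\exp u_i$. Then $\widetilde\psi_nt_i=t_i^n$.

**Integrality.** Consider a prime $\mathfrak l\mid\ell$ of $E$. For almost all $\mathfrak l$, the scheme $X$ is smooth along $x$, the $e_i$ form an integral basis of the conormal module, and $\widetilde\psi_\ell$ is a Frobenius lift. By Lemma 3, the completion along $x$ is then $O_{E_{\mathfrak l}}[[t-1]]$. So each $g\in\mathcal O_{X_{\mathbb Q},x}$ has its expansion in $O_E[1/b][[t-1]]$ for some $b$.

**Convergence.** An analytic germ with differential $n_0\cdot\mathrm{Id}$ is analytically linearizable over every completion of $E$. At archimedean places this is Poincaré's theorem. At finite places it follows from the theorem of Herman and Yoccoz [HY]. Their Diophantine condition holds because $|n_0^j-n_0|_\ell\gg1/j$ for $j\ge2$. Therefore the expansion of $g$ converges near $t=1$ at every place.

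**Continuation.** Embed $E$ in $\mathbb C$ and let $\Phi$ be the local inverse of $u$. As in the classical theory of commuting maps [DS], the equation $\Phi(n_0u)=\psi_{n_0}\Phi(u)$ extends $\Phi$ to a holomorphic map $\mathbb C^d\to X(\mathbb C)$. So $g\circ\Phi$ is meromorphic on $\mathbb C^d$. By Lemma 6, it is algebraic over $\mathbb C(e^{u_1},\dots,e^{u_d})$.

**Rationality.** Let $\Pi\subset\mathbb C^d$ be the period lattice of the exponential map. The translates of $g\circ\Phi$ by $\Pi$ are roots of one polynomial, so there are finitely many. As $F$ is finitely generated, there is $k\ge1$ such that every $g\circ\Phi$ is $k\Pi$-periodic.

Replace $u$ by $u/k$, and $t$ accordingly. Now $g\circ\Phi$ is a meromorphic function on $(\mathbb C^\times)^d$ that is algebraic over $\mathbb C(t)$. Over a Zariski open set it gives a section of the connected covering defined by its minimal polynomial. So it is rational. Its Taylor coefficients at $t=1$ lie in $E$, so it belongs to $E(t)$. This gives the equivariant embedding.

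Finally, let $u\in\mathbb C^d$. The coordinates of an affine neighbourhood of $\Phi(u)$ pull back to rational functions that are holomorphic, hence regular, at $e^u$. So $\pi$ is a morphism. ∎

## 6. The remaining primes

Assume now the hypotheses of Theorem A. The *Gauss valuation* of $E(t)$ at a prime $\mathfrak P$ of $E$ is $\sum c_at^a\mapsto\min v_{\mathfrak P}(c_a)$.

**Proposition 8.** *There are an integer $m$ with the same prime factors as $N$ and an embedding $F\subset\mathbb Q(\mu_m)(t)$ under which $\Psi_n$ restricts to $\psi_n$ for all $n$ prime to $N$. Moreover, for each $p\nmid N$, some Gauss valuation above $p$ has a centre on $X$.*

*Proof.* Start with $m$, $E$ and $\pi$ from Proposition 7. Let $\pi$ be finite flat of degree $\delta$ over a dense open set $U\subset X_{\mathbb Q}$. Put $k=(2\delta)!$. Let $C\subset X\times T_{\mathbb Z}$ be the closure of the image of $(\pi,[k])$. The product is a Λ-scheme, with $\psi_n=[n]$ on $T$.

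*The scheme $C$ is stable under $\psi_p$ for every $p\nmid N$.* Let $y\in U$ be Teichmüller at $p$. By Lemma 1(d), it is fixed by $\psi_\ell$ for some prime $\ell\equiv1\bmod m$. So $[\ell]$ maps the finite set $\pi^{-1}(y)$ into itself, and its points are torsion.

These points have degree at most $\delta$ over $\mathbb Q_p^{\rm ur}$. The $p$-part of their order is therefore at most $2\delta$. Hence their $k$-th powers have order prime to $p$ and are Teichmüller.

By Lemma 1(c), $C$ thus contains a dense set of Teichmüller points of $X\times T$. On these points $\psi_p$ acts as a Galois element, so it preserves $C$. Also $C_p\ne\emptyset$.

*The map $C_p\to T_{\mathbb F_p}$ is dominant.* The map $C_{\mathbb Q}\to T_{\mathbb Q}$ is generically finite, so some Teichmüller point of $C$ lies in a finite fibre. By Lemma 1(a), its reduction also lies in a finite fibre. Since $C_p$ has pure dimension $d$, the claim follows.

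*Choice of a new embedding.* Put $s=t^k$, $E'=E(\mu_k)$ and $\Omega=E'(s^{\mathbb Q^d})$. Each $[n]$ is an automorphism of $\Omega$. Let $\Sigma$ be the finite nonempty set of points of $C(\Omega)$ above $s\in T(\Omega)$. These are the $\mathbb Q(s)$-embeddings of $\mathbb Q(C)$ in the Galois extension $E'(t)$ of $\mathbb Q(s)$.

For $p\nmid N$, define
$$\theta_p(y)=[p]^{-1}(\psi_py)\qquad(y\in\Sigma),$$
where $[p]^{-1}$ acts through $\Omega$. The maps $\theta_p$ preserve $\Sigma$. They commute with each other and with $\operatorname{Gal}(E'/\mathbb Q)$. They all permute any minimal nonempty stable subset. So some $y\in\Sigma$ is periodic under every $\theta_p$.

Fix $p\nmid N$. By the dominance just proved, the Gauss valuation of $\mathbb Q(s)$ at $p$ extends to a valuation centred on $C$. Extend it along $y$ to $\Omega$. The residues of the $s_i$ are algebraically independent, so the extension is the Gauss valuation at some $\mathfrak P\mid p$. Thus $y$ is integral for this valuation.

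Let $\tau\in\operatorname{Gal}(E'/\mathbb Q)$ be any Frobenius element at $\mathfrak P$. On the residue field of $\Omega$, the $p$-th power map is $\tau[p]$. So $\tau y$ and $\theta_py$ have the same reduction. Both are $\theta_p$-periodic. Since $[p]$ is an isometry, $\theta_p$ contracts by (1). Therefore
$$\tau y=\theta_py.$$

This holds for every choice of $\tau$, so inertia at $p$ fixes $y$. Hence $y$ is defined over $\mathbb Q(\mu_{m'})(t)$, where all prime factors of $m'$ divide $N$. The displayed equation becomes $\psi_py=\Psi_py$. Project $y$ to $X$ and take $m=m'N$. ∎

## 7. Proof of Theorem A

Take the embedding of Proposition 8. Put $E=\mathbb Q(\mu_m)$ and $A=\mathbb Z[1/N,\mu_m]$. Let $\pi:T_{\overline{\mathbb Q}}\dashrightarrow X_{\overline{\mathbb Q}}$ be the associated map.

The translations that fix $\pi$ form a finite group. Replacing $T$ by the quotient preserves the conclusions of Proposition 8. So we may assume:
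$$\text{no nontrivial translation fixes }\pi.\tag{4}$$

Let $Y$ be the normalization of $X$ in $E(t)$. It is a separated $A$-scheme, finite and surjective over $X$. By functoriality, $\Psi_n$ acts on $Y$ over $\psi_n$ for all $n$ prime to $N$.

### Step 1: domains of definition

*Let $M$ be a finitely generated saturated monoid generating $\mathbb Z^d$. The domain of definition $W_M$ of the birational map $\operatorname{Spec}A[M]\dashrightarrow Y$ is $T$-stable.*

For $n\equiv1\bmod m$, the map $[n]$ is a finite surjective endomorphism of the normal scheme $\operatorname{Spec}A[M]$. If a rational function $f$ has $[n]f$ regular at $z$, then $f$ is regular at $[n]z$. This follows from going down, applied to the polar divisors of $f$. Since $[n]$ is a morphism on $Y$, we get $[n]W_M\subset W_M$.

Let $z$ be an $\overline{\mathbb F}_p$-point outside $W_M$. Choose $n>1$, prime to $p$, with $n\equiv1\bmod m$ and $[n]z=z$. Then $\zeta z\notin W_M$ for every $\zeta\in T[n^\infty]$. These $\zeta$ are Zariski dense in $T_{\overline{\mathbb F}_p}$, so the whole orbit of $z$ lies outside $W_M$. Stability can be checked on such points, so the claim follows.

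Now take $M=\mathbb Z^d$. The $\Psi_n$ permute the Gauss valuations above each $p\nmid N$ transitively, so all of them have centres on $Y$. Thus $W_M$ meets every closed fibre of $T_A$. By $T$-stability, **$T_A\to Y$ is a morphism**.

### Step 2: the divisors of $Y$

Let $D$ be a prime divisor of $Y$ with valuation $v$. Put $w(a)=v(t^a)$ for $a\in\mathbb Z^d$.

If $w=0$, then $v$ has a centre $z$ on $T_A$. By Step 1,
$$\mathcal O_{Y,D}\subset\mathcal O_{T_A,z}\subset\mathcal O_v=\mathcal O_{Y,D}.$$
So $v$ is the valuation of a prime divisor of $T_A$.

There are finitely many $D$ with $w\ne0$. Call them *boundary divisors*. For these we claim that
$$v\Big(\sum c_at^a\Big)=\min\{w(a):c_a\neq0\}\qquad(c_a\in E).\tag{5}$$

Choose $p$ such that $D$ meets $Y_p$. The map $\psi_p$ is quasi-finite along $X_p$, so $\Psi_p$ is quasi-finite near $Y_p$. It therefore sends boundary divisors meeting $Y_p$ to boundary divisors meeting $Y_p$.

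By finiteness, some $v'=v\circ\Psi_p^i$ satisfies $v'\circ[n]=cv'$, where $n>1$ is a power of $p$ congruent to $1$ modulo $m$. Evaluating on monomials gives $c=n$. Evaluating on constants shows that $v'$ is trivial on $E$.

Let $z$ be the centre of $v'$ on the torus $\operatorname{Spec}E[\ker w]$. The étale map $[n]$ fixes $z$, so $[n]\mathfrak m_z$ generates $\mathfrak m_z$. If $\mathfrak m_z\neq0$, the positive number $e=\min v'(\mathfrak m_z)$ would satisfy $ne=e$. So $\mathfrak m_z=0$.

Thus $v'$ is trivial on the field $E(\ker w)$. This field is finite over its image under $\Psi_p^i$, so $v$ is trivial on it too. Grouping the terms of $\sum c_at^a$ by the value of $w(a)$ gives (5).

### Step 3: $Y$ is toric

Let $y\in Y$ be a closed point above a prime $\mathfrak P$ of $A$. Put
$$M=\{a:t^a\in\mathcal O_{Y,y}\}.$$
This monoid is defined by the inequalities $w(a)\ge0$ for the boundary divisors through $y$. So it is finitely generated and saturated. By (5),
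$$\mathcal O_{Y,y}\cap A_{\mathfrak P}[t^{\pm1}]=A_{\mathfrak P}[M].$$

Write a nonzero $f\in\mathcal O_{Y,y}$ as $P/Q$ in lowest terms in the factorial ring $A_{\mathfrak P}[t^{\pm1}]$. By Step 2, $Q$ is a unit along every non-boundary divisor through $y$.

Write $Q=\sum c_at^a$ with all $c_a\neq0$. By (5) and normality, each $t^a/Q$ lies in $\mathcal O_{Y,y}$. Since $\sum c_at^a/Q=1$, some $t^{a_0}/Q$ is a unit. Hence
$$f=\frac{Pt^{-a_0}}{Qt^{-a_0}}$$
has numerator and denominator in $A_{\mathfrak P}[M]$, and the denominator is a unit at $y$.

So $\mathcal O_{Y,y}$ is a localization of $A[M]$. In particular $M$ generates $\mathbb Z^d$, and a neighbourhood $V$ of $y$ is identified with an open subset of $W_M$. By Step 1, translation gives a morphism $T\times V\to W_M\to Y$. These morphisms glue to an action of $T$ on $Y$.

Let $Y^\circ$ be the complement of the boundary divisors, that is, the locus where all the $t_i$ are units. It is $T$-stable. It is dense in every fibre, because boundary divisors are horizontal by (5). The equivariant morphism $Y^\circ\to T_A$ is therefore surjective. Its composite with $T_A\to Y$ is the inclusion, so $Y^\circ\cong T_A$. Thus $Y$ is toric.

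### Step 4: the Galois group

Let $\gamma$ be an $F$-embedding of $E(t)$ in its algebraic closure, and put $\sigma=\gamma|_E$. The point $\xi=(t,\gamma t)$ lies on
$$Z=\{(a,b)\in T\times T:\pi(a)=\pi^\sigma(b)\}.$$
Let $\Gamma$ be the closure of $\xi$ over $\overline{\mathbb Q}$. It has dimension $d$ and dominates both factors.

By equivariance, all the points $\xi^{1+mj}$ with $j\geq0$ lie on components of $Z$ that dominate the first factor. These components have dimension $d$. So the algebraic subgroup generated by $\xi^m$ has dimension at most $d$.

This subgroup is defined over $\mathbb Q$, so it contains $[m]\Gamma$, which must be one of its components. Hence $\Gamma$ is a coset of a subtorus.

The kernel of either projection of this subtorus consists of translations fixing $\pi$ or $\pi^\sigma$. By (4), both kernels are trivial. Therefore $\gamma t=c\,t^B$ with $B\in\mathrm{GL}_d(\mathbb Z)$ and $c\in T(\overline{\mathbb Q})$.

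The graph of $t\mapsto c^{m+1}t^B$ is $[m+1]\Gamma$, so it also lies in $Z$. Thus translation by $c^m$ fixes $\pi^\sigma$, and $c^m=1$.

So every $\gamma$ is a monomial automorphism of $E(t)$. Hence $E(t)/F$ is Galois with a monomial group $G$, and the normalization of $X$ is $Y/G$. This proves Theorem A. ∎

*Proof of the Corollary.* A nonzero λ-ring has characteristic zero, so Theorem A applies with $N=m=1$. The scheme $Y$ is affine and contains $T_{\mathbb Z}$. By (5), $\mathcal O(Y)=\mathbb Z[M]$, where $M$ is defined by the inequalities $w\ge0$ for all boundary divisors. So $R\subset\mathbb Z[M]$, and the normalization of $R$ is $\mathbb Z[M]^G$. The inclusion commutes with the $\psi_n$, hence with the λ-operations.

Conversely, each $\mathbb Z[M]^G$ is a normal finitely generated domain in which no prime is invertible. It is a λ-subring of $\mathbb Z[M]$ because $G$ commutes with the λ-operations. ∎

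## References

[B] J. Borger, *Λ-rings and the field with one element*, arXiv:0906.3146.

[BS1] J. Borger, B. de Smit, *Galois theory and integral models of Λ-rings*, Bull. London Math. Soc. 40 (2008).

[BS2] J. Borger, B. de Smit, *Explicit class field theory and the algebraic geometry of Λ-rings*, arXiv:1809.02295.

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[BM] A. Buium, L. E. Miller, *Arithmetic differential geometry in the arithmetic PDE setting, II: curvature and cohomology*, arXiv preprint, 2022.

[C] F. J.-B. J. Clauwens, *Commuting polynomials and λ-ring structures on $\mathbb Z[x]$*, J. Pure Appl. Algebra 95 (1994).

[D] S. Dasgupta, *Ranks of matrices of logarithms of algebraic numbers I: the theorems of Baker and Waldschmidt–Masser*, arXiv:2303.02037.

[DS] T.-C. Dinh, N. Sibony, *Sur les endomorphismes holomorphes permutables de $\mathbb P^k$*, Math. Ann. 324 (2002).

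[H] G. Henniart, *Représentations ℓ-adiques abéliennes*, Séminaire de Théorie des Nombres, Paris 1980–81, Birkhäuser, 1982.

[HY] M. Herman, J.-C. Yoccoz, *Generalizations of some theorems of small divisors to non archimedean fields*, Lecture Notes in Math. 1007 (1983).

[JSX] Z. Ji, J. Song, J. Xie, *Exceptional maps and abelian points in backward orbits*, arXiv:2609.24701.

[JXZ] Z. Ji, J. Xie, G.-R. Zhang, *Cyclotomic integral points for affine dynamics*, arXiv:2511.13443.

[K] N. Katz, appendix to P. Deligne, *Cristaux ordinaires et coordonnées canoniques*, Lecture Notes in Math. 868 (1981).

[MS] V. B. Mehta, V. Srinivas, *Varieties in positive characteristic with trivial tangent bundle*, Compositio Math. 64 (1987).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[Wa] M. Waldschmidt, *Transcendance et exponentielles en plusieurs variables*, Invent. Math. 63 (1981).

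[W] C. Wilkerson, *Lambda-rings, binomial domains, and vector bundles over $\mathbb CP(\infty)$*, Comm. Algebra 10 (1982).
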